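\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\sumd}{\sideset{}{^d}\sum}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

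\title{The second moment of twisted $\GL(3)$ $L$-functions to almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any unitary cuspidal automorphic representation of $\GL(3)$ over $\mathbb Q$. We prove the conjectured asymptotic formula
\[
\frac1{2T}\int_{-T}^{T}\ \sumb_{\chi \bmod q}\left|L\big(\tfrac12+it,\pi\otimes\chi\big)\right|^2dt\sim 3c_\pi(q)\,\phi^\flat(q)\log q
\]
for almost all individual moduli $q$ coprime to the conductor of $\pi$, and for almost all primes $q$, whenever $T\le 1$ and $T\log q\to\infty$. Here $\chi$ runs over the $\phi^\flat(q)$ primitive even characters modulo $q$. At the central point we bound the mean square over $q$ of the second moment by its conjectured order of magnitude. The results are unconditional. The proof reads this mean square as an average of lattice point counts in dimension three, and uses the functional equation to show that lattices with a short vector contribute little.
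\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict the mean square of $L(\frac12+it,\pi\otimes\chi)$ when $\pi$ is a fixed automorphic representation and $\chi$ runs over the primitive characters to one large modulus $q$. In degree two the prediction is a theorem. It contains the fourth moment of Dirichlet $L$-functions, which Young \cite{Young} evaluated with a power saving for prime $q$, and the second moment of twisted modular $L$-functions, treated by Blomer and Mili\'cevi\'c \cite{BM} and by Kowalski, Michel and Sawin \cite{KMS}.

In degree three the approximate functional equation has $q^{3/2}$ terms, while there are only $q$ characters. Orthogonality therefore gives the bound $q^{3/2+\varepsilon}$ for a moment that should have size $q^{1+o(1)}$. The same obstruction arises for the sixth moment of the zeta function. For a $\GL(3)$ cusp form in the $t$-aspect, Dasgupta, Leung and Young \cite{DLY} have lowered the exponent $3/2$ to $4/3$, which is still far from an asymptotic formula.

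Asymptotic formulas in degree three have been obtained by summing over the modulus as well. Conrey, Iwaniec and Soundararajan \cite{CIS} did this for the sixth moment of Dirichlet $L$-functions with an integral over $t$, and Chandee, Li, Matom\"aki and Radziwi{\l\l} \cite{CLMR6} did it at the central point. Chen and Lin \cite{ChenLin}, whose paper prompted this one, evaluated the second moment of $L(\frac12,\chi)L(\frac12,f\otimes\chi)$ on average over factorable moduli, assuming Selberg's eigenvalue conjecture. For cuspidal $\pi$ on $\mathrm{PGL}(3)$, Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} obtained a power saving after summing over $q\asymp Q$ and integrating over $t\asymp T$, where $Q^\varepsilon\le T\le Q^{1/3-\varepsilon}$. They point out that the formula is expected to hold for each individual $q$.

These works rest on the asymptotic large sieve, which exchanges $q$ for a complementary divisor. They show that the errors belonging to different moduli cancel in the sum, but not that any one of these errors is small. We prove that almost all of them are small, for every cuspidal representation of $\GL(3)$.

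Let $\pi$ be a cuspidal automorphic representation of $\GL(3,\mathbb A_{\mathbb Q})$ with unitary central character and conductor $\n$, and write $L(s,\pi)=\sum\lambda(n)n^{-s}$. We call $q$ \emph{admissible} if $(q,\n)=1$ and $q\not\equiv2\pmod 4$. The symbol $\sum^\flat$ denotes a sum over primitive even characters, and $\phi^\flat(q)$ is their number. Put
\[
c_\pi(q)=\Res_{s=1}\sum_{(n,q)=1}\frac{|\lambda(n)|^2}{n^s},\qquad
\mathcal M(q,t)=\frac1{\phi^\flat(q)}\ \sumb_{\chi\bmod q}\left|L\big(\tfrac12+it,\pi\otimes\chi\big)\right|^2 .
\]

\begin{cor}\label{cor:main}
Let $0<T(q)\le1$ satisfy $T(q)\log q\to\infty$. There is a set of integers, having $O(x(\log x)^{-4/3})$ elements up to $x$, such that
\[
\frac1{2T(q)}\int_{-T(q)}^{T(q)}\mathcal M(q,t)\,dt\sim 3c_\pi(q)\log q
\]
as $q\to\infty$ through admissible moduli outside this set. In particular the formula holds for almost all admissible moduli and for almost all primes.
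\end{cor}

The condition on $T(q)$ says only that the interval is long compared with the mean spacing of the zeros. The corollary follows from our main theorem, in which $\cQ$ denotes the set of admissible $q\in(Q,2Q]$.

\begin{thm}\label{thm:main}
Let $Q$ be large and $(\log Q)^{-1/4}\le\eta\le\frac12$. For all $q\in\cQ$, with at most
\[
O_{\pi,\varepsilon}\big(\eta^{-4}Q(\log Q)^{-2+\varepsilon}\big)
\]
exceptions, every interval $I\subset[-1,1]$ of length $|I|\ge\eta^{-4}/\log Q$ satisfies
\begin{equation}\label{eq:main}
\frac1{|I|}\int_I\mathcal M(q,t)\,dt=\big(3+O_\pi(\eta)\big)c_\pi(q)\log q .
\end{equation}
For the same moduli, $\mathcal M(q,0)\le(6+O_\pi(\eta))c_\pi(q)\log q$.
\end{thm}

At the central point we also obtain a bound of the conjectured order in mean square over the modulus. The large sieve gives $Q^{7/2+\varepsilon}$ for this sum. As usual $\sum^*$ runs over all primitive characters.

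\begin{thm}\label{thm:central}
For $Q\ge2$,
\[
\sum_{\substack{q\le Q\\ (q,\n)=1}}\bigg(\ \sumstar_{\chi\bmod q}\left|L\big(\tfrac12,\pi\otimes\chi\big)\right|^2\bigg)^2\ll_\pi Q^3(\log Q)^2 .
\]
\end{thm}

The method also determines the variance of $\lambda(n)$ in arithmetic progressions to individual moduli.

\begin{thm}\label{thm:AP}
Let $V$ be smooth and supported on $[\frac12,1]$. For $N\ge1$ and $Q\ge N^{2/3}$,
\[
\sum_{Q<q\le2Q}\bigg(\sum_{a\bmod q}\Big|\sum_{n\equiv a\bmod q}\lambda(n)V\Big(\frac nN\Big)\Big|^2-\sum_n\Big|\lambda(n)V\Big(\frac nN\Big)\Big|^2\bigg)^2\ll_{\pi,V}N^{8/3}.
\]
\end{thm}

The diagonal term has size $N$, so this is an asymptotic formula for almost all $q$ as soon as $Q/N^{2/3}\to\infty$. For divisor functions, such variances were studied on average over $q$ by Harper and Soundararajan \cite{HS} and by Rodgers and Soundararajan \cite{RoS}. Nguyen \cite{Nguyen} treated individual $q$ when the dual sum is shorter than $q$.

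\begin{rem}
(a) We assume neither the Ramanujan conjecture nor Selberg's conjecture, and $\pi$ need not be self-dual. The proof for odd characters is identical.

(b) Unlike the averaged formulas of \cite{ChenLin,CLMR6}, formula \eqref{eq:main} gives only the leading term, and it does not reach the single point $t=0$. There we lose a factor $2$ in the upper bound. The integral over $t$ is used to remove just one term, the sum $\cU(t)$ in \eqref{eq:U}, which carries the root numbers. We do not treat non-cuspidal $\pi$, for which poles contribute further terms.
\end{rem}

\subsection{Sketch of Proof}
Put $S(\alpha)=\sum_{n\asymp N}\lambda(n)n^{-1/2}e(n\alpha)$, and let $\nu$ be the measure $|S(\alpha)|^2d\alpha$ on $\R/\Z$. It has bounded mass. The terms $n\asymp N$ contribute to the second moment modulo $q$ roughly
\[
\sum_{x\bmod q}|S(x/q)|^2\approx N\,\nu\{\alpha:\|q\alpha\|\le q/N\}.
\]
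We square this and sum over $q\le Q$. The result is $N^2$ times the $\nu\otimes\nu$-average of the number of $q\le Q$ for which $\|q\alpha\|$ and $\|q\beta\|$ are both $O(Q/N)$. This is the number of points in a cube of side $Q$ of a three-dimensional lattice $\Lambda(\alpha,\beta)$ of covolume $N^2$. One expects $Q^3/N^2$ points, and this exceeds $1$ exactly when $N\le Q^{3/2}$. So the threshold in Dirichlet's theorem on simultaneous approximation is the length of the approximate functional equation in degree three.

If the shortest vector of $\Lambda(\alpha,\beta)$ has length $Y$, the error in the count is $O(Q^2/Y^2)$. For general coefficients, lattices with small $Y$ can dominate, because rational points with a common denominator cluster. This is the familiar difficulty with the large sieve in higher dimensions (see Zhao \cite{Zhao}). However, a short vector is itself a simultaneous approximation, with denominator at most $Y$. The $\nu\otimes\nu$-measure of these lattices is therefore bounded by the quantity we started with, at modulus $Y$ in place of $Q$. Moreover $N>Y^{3/2}$ now, so the functional equation shortens the sum and returns it to the admissible range.

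Suppose that the mean square is at most $BY^3$ at every scale $Y$. Then the lattices with $Y\le\delta N^{2/3}$ contribute $O(\delta BQ^3)$, and the others contribute $O(\delta^{-2}Q^3)$. Hence $B\ll\delta^{-2}+\delta B$, which forces $B\ll1$. Once this is known, the same lattice count with its main term retained gives the variance over $q$.

Bounding a family by a smaller copy of itself goes back to Heath-Brown's quadratic large sieve \cite{HB}. Li \cite{Li} combined this idea with the functional equation of a cusp form. Controlling lattice point counts through the measure of the cusp is the theme of Eskin, Margulis and Mozes \cite{EMM}. The passage between characters and exponential sums follows Gallagher \cite{Gallagher}, and \cite{HS} also approaches variances through $S(\alpha)$.

\section{A hybrid moment}

All our results are derived from Theorem \ref{thm:hybrid} below. Its integral over $t$ is needed to close the recursion.

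Fix a smooth $W\ge0$ supported on $[\frac12,2]$ such that $\sum_{j\in\Z}W(y/2^j)=1$ for $y>0$. For real $N>0$ put
\[
A_N(\chi,t)=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+it}}W\Big(\frac nN\Big),
\]
which vanishes if $N\le\frac12$, and define
\begin{equation}\label{eq:H}
\cH(X,N)=\bigg(\sum_{r\le X}\bigg(\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}\int_{|t|\le X/r}|A_N(\chi,t)|^2\,dt\bigg)^2\bigg)^{1/2}.
\end{equation}
Here $r$ is not required to be coprime to $\n$, and $r=1$ is included. Note that $\cH(X,N)^{1/2}$ is a norm of the function $A_N$, so that Minkowski's inequality applies to it.

\begin{thm}\label{thm:hybrid}
Uniformly for $X,N>0$ we have $\cH(X,N)\ll_\pi X^{3/2}$.
\end{thm}

\section*{Notation and assumptions}
Implied constants may depend on $\pi$, on $\varepsilon$ and on fixed test functions. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The symbol $\sum^d_M$ denotes a sum over $M=1,2,4,\dots$. We put
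\[
\omega(u)=(1+|u|)^{-10},\qquad [V]_M=\max_{0\le j\le20}\ \sup_{M/3\le y\le3M}|y^jV^{(j)}(y)|,\qquad \cL=\log\log Q .
\]
We fix a real even Schwartz function $k$ whose Fourier transform $\int k(u)e(-u\xi)\,du$ equals $1$ on $[-4,4]$ and vanishes outside $[-5,5]$.

A \emph{gauge} is a positive function $h$ on $(0,\infty)$ such that
\begin{equation}\label{eq:gauge}
a^{3/2}h(X)\le h(aX)\le a^3h(X)\qquad(a\ge1,\ X>0).
\end{equation}
Implied constants never depend on a gauge. If $\cH(X,N)\le h(X)$ for all $X$ and $N$, then a dyadic decomposition in $t$ gives
\begin{equation}\label{eq:weighted}
\bigg(\sum_{r\le X}\bigg(\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}\int_\R|A_N(\chi,t)|^2\,\omega\Big(\frac{rt}X\Big)dt\bigg)^2\bigg)^{1/2}\ll\sum_{j\ge0}2^{-10j}h(2^jX)\ll h(X).
\end{equation}

\section{Preliminary setup}

\subsection{Some lemmas}
We use the following standard facts. They are summarized in \cite[\S2]{RuS} and \cite[Chapter 5]{IK}.

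Let $\chi$ be primitive modulo $r$. The function $L(s,\pi\otimes\chi)$ is entire, has polynomial growth in vertical strips, and satisfies
\begin{equation}\label{eq:FE}
L\big(\tfrac12+s,\pi\otimes\chi\big)=\epsilon_\chi\,\mathfrak q_\chi^{-s}\,\frac{\overline{\gamma(\frac12-\bar s)}}{\gamma(\frac12+s)}\,\overline{L\big(\tfrac12-\bar s,\pi\otimes\chi\big)} .
\end{equation}
Here $|\epsilon_\chi|=1$, and $\gamma(s)=\prod_{j=1}^3\Gamma_\R(s+\mu_j)$ depends on $\chi$ only through its parity. We have $\mathfrak q_\chi=\n r^3$ if $(r,\n)=1$, and $\mathfrak q_\chi\asymp r^3$ in general, by the stability of local factors under highly ramified twists \cite{JS}. By \cite{LRS,MS}, we have $\re\mu_j\ge-\frac25$, and the inverse roots of the Euler factor of $\pi\otimes\chi$ at any prime $p$ have modulus at most $p^{2/5}$. Finally, $(s-1)L(s,\pi\times\widetilde\pi)$ is entire, has polynomial growth in strips and is non-zero at $s=1$, and
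\begin{equation}\label{eq:RS}
\sum_{n\le x}|\lambda(n)|^2\ll x .
\end{equation}

Let $\alpha_1(p),\alpha_2(p),\alpha_3(p)$ be the inverse roots for $\pi$. Let $\rho$ be the completely multiplicative function with $\rho(p)=\max(1,|\alpha_1(p)|,|\alpha_2(p)|,|\alpha_3(p)|)$. Then $\rho(p)\le p^{2/5}$ and $|\lambda(p^\nu)|\le\binom{\nu+2}2\rho(p)^\nu$. If $p\nmid\n$, unitarity shows that the elementary symmetric functions of the $\alpha_j(p)$ have moduli $|\lambda(p)|$, $|\lambda(p)|$ and $1$. Hence $\rho(p)\le2+|\lambda(p)|$ for such $p$. By \eqref{eq:RS} we have $\prod_p(1+|\lambda(p)|^2p^{-\sigma})\ll(\sigma-1)^{-1}$ for $1<\sigma\le2$. It follows that
\begin{equation}\label{eq:rho}
\sum_{p\le x}\frac{\rho(p)^2}p\ll\log\log x\quad(x\ge10),\qquad\sum_d\frac{\rho(d)^2}{d^\sigma}<\infty\quad(\sigma>1).
\end{equation}

The first lemma compares additive and multiplicative characters of $\R$.

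\begin{lem}\label{lem:arch}
Let $b_n$ be supported on $[M/2,2M]$, put $B(t)=\sum b_nn^{-it}$, and let $V$ be smooth on $(0,\infty)$. Then
\begin{align}
\Big|\sum b_nV(n)\Big|&\ll[V]_M\int_\R|B(t)|\,\omega(t)\,dt,\label{eq:archA}\\
\int_{-T}^T\Big|\sum b_nV(n)e\Big(\frac{n\tau}M\Big)\Big|^2d\tau&\ll[V]_M^2\,\frac T{1+T}\int_\R|B(t)|^2\,\omega\Big(\frac t{1+T}\Big)dt&&(T>0),\label{eq:archB}\\
\int_{-T}^T|B(t)|^2\,dt&\ll\int_\R\Big|\sum b_ne\Big(\frac{n\tau}M\Big)\Big|^2\omega\Big(\frac\tau T\Big)d\tau&&(T\ge1).\label{eq:archC}
\end{align}
\end{lem}

\begin{proof}
Let $U$ be smooth, supported on $[\frac13,3]$ and equal to $1$ on $[\frac12,2]$. Mellin inversion gives
\[
\sum b_nV(n)e\Big(\frac{n\tau}M\Big)=\frac1{2\pi}\int_\R B(t)M^{it}J(\tau,t)\,dt,\qquad J(\tau,t)=\int_0^\infty U(y)V(My)e(y\tau)y^{it}\frac{dy}y .
\]
Integration by parts shows that $J(\tau,t)\ll[V]_M(1+|t|)^{-20}$ if $|\tau|\le1$ or $|t|\ge20|\tau|$. This gives \eqref{eq:archA}, and by Cauchy--Schwarz it gives \eqref{eq:archB} for $T\le1$.

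Let $T\ge1$. The operator with kernel $J$ is the composition of a Mellin transform, a multiplication and a Fourier transform, so its norm on $L^2(\R)$ is $O([V]_M)$. We use this on the range $|t|\le20T$. On the range $|t|>20T$ we use the decay of $J$ and Cauchy--Schwarz. This proves \eqref{eq:archB}.

The proof of \eqref{eq:archC} is the same, starting from Fourier inversion for $U(y)y^{-it}$. The kernel is now $\int U(y)y^{-it}e(-y\tau)\,dy$. It defines a bounded operator on $L^2(\R)$, and it is $O((1+|\tau|)^{-20})$ for $|\tau|\ge|t|$.
\end{proof}

The next lemma makes the same comparison modulo $c$. For a finitely supported function $w$ on the positive integers, write
\[
A(\chi;w)=\sum_n\frac{\lambda(n)\chi(n)}{\sqrt n}w(n),\qquad w_\ell(n)=w(\ell n).
\]

\begin{lem}\label{lem:char}
There are numbers $g(d,\ell)\ge0$, depending only on $\pi$, with $g(1,\ell)=\mathbf 1_{\ell=1}$ and
\begin{equation}\label{eq:g}
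\sum_{d,\ell}g(d,\ell)d^{-3/2}<\infty,
\end{equation}
which have the following property. Let $\psi$ be any Dirichlet character, and put
\[
S(\alpha)=\sum_n\frac{\lambda(n)\psi(n)}{\sqrt n}w(n)e(n\alpha).
\]
Then for every $c\ge1$,
\begin{equation}\label{eq:char}
0\le\sum_{x\bmod c}\Big|S\Big(\frac xc\Big)\Big|^2-\frac c{\phi(c)}\ \sumstar_{\chi\bmod c}|A(\psi\chi;w)|^2\le\sum_{\substack{dr=c\\ d>1}}\sum_\ell g(d,\ell)\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}|A(\psi\chi;w_\ell)|^2 .
\end{equation}
This remains true if $S(\alpha)$ is replaced by $\frac12(S(\alpha)\pm S(-\alpha))$ and the sum over $\chi\bmod c$ is restricted to $\chi(-1)=\pm1$.
\end{lem}

\begin{proof}
Let $(a_n)_{n\in\Z}$ be finitely supported. We have
\[
\sum_{x\bmod c}\Big|\sum_na_ne\Big(\frac{nx}c\Big)\Big|^2=c\sum_{b\bmod c}\Big|\sum_{n\equiv b\bmod c}a_n\Big|^2 .
\]
Sort the classes $b$ by $u=(b,c)$, use orthogonality of the characters modulo $c/u$, and sort these by their conductor $r$. The last expression becomes
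\begin{equation}\label{eq:identity}
\sum_{uvr=c}\frac c{\phi(vr)}\ \sumstar_{\chi\bmod r}\Big|\sum_{(m,v)=1}a_{um}\chi(m)\Big|^2 .
\end{equation}
We take for $a_n$ the coefficients of $S$. The term $u=v=1$ is the one subtracted in \eqref{eq:char}, which proves the lower bound. Replacing $S(\alpha)$ by $\frac12(S(\alpha)\pm S(-\alpha))$ multiplies each innermost sum by $\frac12(1\pm\chi(-1))$. So the last assertion will follow from the same bound for the remaining terms.

By multiplicativity,
\[
\sum_{(m,v)=1}\frac{\lambda(um)}{m^s}=L(s,\pi)\sum_{j\mid(uv)^\infty}\frac{b_{u,v}(j)}{j^s}
\]
for certain numbers $b_{u,v}(j)$. The sum $\beta(u,v)=\sum_j|b_{u,v}(j)|j^{-1/2}$ is a product over $p\mid uv$. If $p^\nu\,\|\,u$ with $\nu\ge0$, the factor at $p$ is at most
\[
\Big(1+\frac{\rho(p)}{\sqrt p}\Big)^3\sum_{i\ge0}\binom{\nu+i+2}2\frac{\rho(p)^{\nu+i}}{p^{i/2}}\ll(\nu+1)^2\rho(p)^\nu .
\]
Hence $\beta(u,v)\ll(uv)^\varepsilon\rho(u)$. The innermost sum in \eqref{eq:identity} equals
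\[
\frac{\psi(u)}{\sqrt u}\sum_j\frac{b_{u,v}(j)\psi\chi(j)}{\sqrt j}A(\psi\chi;w_{uj}).
\]
We apply Cauchy--Schwarz and the inequality $\phi(vr)\ge\phi(v)\phi(r)$. This gives \eqref{eq:char} with
\[
g(d,\ell)=\sum_{uv=d}\ \sum_{j:\,uj=\ell}\frac v{\phi(v)}\,\beta(u,v)\,\frac{|b_{u,v}(j)|}{\sqrt j}.
\]
Since $\sum_\ell g(d,\ell)\ll d^\varepsilon\rho(d)^2$, the bound \eqref{eq:g} follows from \eqref{eq:rho}.
\end{proof}

The recursion uses the functional equation in the following form.

\begin{lem}\label{lem:FE}
Let $\chi$ be primitive modulo $r$, and put $\mathfrak c=r^3(1+|t|)^3$ and $\Delta(y)=\min(y^{1/20},y^{-5})$. Then
\[
|A_N(\chi,t)|\ll\sumd_M\Delta\Big(\frac{MN}{\mathfrak c}\Big)\int_\R|A_M(\chi,t+u)|\,\omega(u)\,du .
\]
\end{lem}

\begin{proof}
We have $D(s):=\sum\lambda(n)\chi(n)n^{-s}=E(s)L(s,\pi\otimes\chi)$, where $E(s)$ is the product of the inverse Euler factors of $\pi\otimes\chi$ at the primes dividing $(r,\n)$. The function $E$ is bounded in fixed vertical strips, and $1/E$ is bounded on $\re s\ge\frac9{20}$. Thus \eqref{eq:FE} gives $D(\frac12+s)=G(s)\overline{D(\frac12-\bar s)}$, with $G$ holomorphic on $\re s\le\frac1{20}$. By Stirling's formula,
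\[
G(\sigma+it+iv)\ll\big(r(1+|t+v|)\big)^{-3\sigma}\ll\mathfrak c^{-\sigma}(1+|v|)^{15}\qquad(-5\le\sigma\le\tfrac1{20}).
\]
Let $\widetilde W$ be the Mellin transform of $W$. We write $A_N(\chi,t)$ as an integral of $D(\frac12+it+s)\widetilde W(s)N^s$, move the contour to $\re s=-5$, and expand the dual series. This gives
\[
A_N(\chi,t)=\sumd_M\frac1{2\pi i}\int_{(-5)}G(it+s)\widetilde W(s)N^s\sum_n\frac{\overline{\lambda(n)\chi(n)}}{n^{1/2-it-s}}W\Big(\frac nM\Big)ds .
\]
In the terms with $MN\le\mathfrak c$ we move the contour to $\re s=\frac1{20}$. For $s=\sigma+iv$, the bound \eqref{eq:archA} shows that the sum over $n$ is $\ll M^\sigma\int|A_M(\chi,t+v+u)|\omega(u)\,du$. The lemma follows from the rapid decay of $\widetilde W$.
\end{proof}

\subsection{Dissection}
Let $q\in\cQ$, let $\chi$ be primitive modulo $q$, and let $|t|\le2$. The usual contour shift \cite[Theorem 5.3]{IK}, applied to \eqref{eq:FE}, gives
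\begin{equation}\label{eq:AFE}
L\big(\tfrac12+it,\pi\otimes\chi\big)=P(\chi,t)+\epsilon_\chi(\n q^3)^{-it}\kappa(t)\overline{P(\chi,t)} .
\end{equation}
Here $\kappa(t)=\overline{\gamma(\frac12+it)}/\gamma(\frac12+it)$ is smooth and has modulus $1$, and
\[
P(\chi,t)=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+it}}V_t\Big(\frac n{\sqrt{\n q^3}}\Big),\qquad V_t(y)=\frac1{2\pi i}\int_{(1)}y^{-s}\frac{\gamma(\frac12+it+s)}{\gamma(\frac12+it)}e^{s^2}\frac{ds}s .
\]
Using the lines $\re s=1$ and $\re s=-\frac1{20}$, we find that
\begin{equation}\label{eq:Vt}
y^jV_t^{(j)}(y)\ll_j(1+y)^{-1},\qquad y^j(V_t-1)^{(j)}(y)\ll_jy^{1/20}.
\end{equation}
Let $N_0$ be the largest power of $2$ not exceeding $Q^{3/2}\exp(-12\cL^3)$. We define the \emph{tail} $R(\chi,t)$ by
\begin{equation}\label{eq:tail}
P(\chi,t)=\sumd_{M\le N_0}A_M(\chi,t)+R(\chi,t).
\end{equation}
The first part will be evaluated asymptotically, and the tail will be bounded.

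\begin{prop}\label{prop:short}
Let $N'$ and $N$ be powers of $2$ with $\frac12\le N'<N\le N_0$. For all but $O(Q(\log Q)^{-2})$ moduli $q\in\cQ$, and for all real $t$,
\[
\frac1{\phi^\flat(q)}\ \sumb_{\chi\bmod q}\Big|\sumd_{N'<M\le N}A_M(\chi,t)\Big|^2=c_\pi(q)\log\frac N{N'}+O\big((\log Q)^\varepsilon(1+|t|)^{50}\big).
\]
\end{prop}

\begin{prop}\label{prop:tail}
We have
\[
\sum_{q\in\cQ}\bigg(\ \sumstar_{\chi\bmod q}\ \sup_{|t|\le2}|R(\chi,t)|^2\bigg)^2\ll Q^3\cL^{12}.
\]
\end{prop}

Both propositions are proved in Section \ref{sec:short}.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

For $q\in\cQ$ the number $\phi^*(q)$ of primitive characters is $\gg Q\cL^{-2}$, and $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$. Put $\m=c_\pi(q)\log Q$. By Lemma \ref{lem:diag} in the appendix, $\m\gg(\log Q)^{1-\varepsilon}$. We write $\langle\,\cdot\,\rangle$ for the mean over the primitive even characters modulo $q$.

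Let $N_1$ be the largest power of $2$ not exceeding $Q^{3/2-\eta^2}$. Since $\eta^2\log Q\ge\sqrt{\log Q}$, we have $N_1<N_0$. Split the sum over $M$ in \eqref{eq:tail} as $P_1+P_2$, where $P_1$ contains the terms with $M\le N_1$.

We discard the exceptional moduli of Proposition \ref{prop:short} for $P_1$ and for $P_2$. We also discard the moduli with $\langle\sup_{|t|\le2}|R|^2\rangle>\eta^2\m$. By Proposition \ref{prop:tail} there are $O(\eta^{-4}Q(\log Q)^{-2+\varepsilon})$ of these. Every remaining modulus satisfies
\begin{equation}\label{eq:P1}
\langle|P_1|^2\rangle=\tfrac32\m+O\big(\eta^2\m(1+|t|)^{50}\big)\quad(t\in\R),\qquad\langle|P_2+R|^2\rangle\ll\eta^2\m\quad(|t|\le2).
\end{equation}
By \eqref{eq:AFE} and Cauchy--Schwarz, for $|t|\le2$ we have
\begin{equation}\label{eq:U}
\mathcal M(q,t)=3\m+2\re\big(\overline{\kappa(t)}\,\cU(t)\big)+O(\eta\m),\qquad\cU(t):=(\n q^3)^{it}\big\langle\overline{\epsilon_\chi}\,P_1(\chi,t)^2\big\rangle .
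\end{equation}
Since $|\cU(t)|\le\langle|P_1|^2\rangle$, this proves the bound for $\mathcal M(q,0)$.

The function $\cU(t)$ is a finite linear combination of exponentials $e^{i\theta t}$, where $\theta=\log(\n q^3/mn)$ and $m,n\le2N_1$. Every such $\theta$ is at least $\xi:=\eta^2\log Q$. By the choice of $k$,
\[
\int_\R\cU(t+40u/\xi)k(u)\,du=0\qquad(t\in\R).
\]
Put $T=|I|$. Let $\Phi$ be a smooth majorant or minorant of $\mathbf 1_I$, with values in $[0,1]$ and derivative $O(1/\eta T)$, which agrees with $\mathbf 1_I$ except within $\eta T$ of the endpoints of $I$. It is supported in $[-2,2]$. With $\Xi=\Phi\overline\kappa$ we obtain
\[
\int_\R\Xi(t)\cU(t)\,dt=\int_\R k(u)\int_\R\big(\Xi(t)-\Xi(t-40u/\xi)\big)\cU(t)\,dt\,du .
\]
For each $u$, the difference in brackets is $O(|u|/\eta T\xi)$. It is supported on a set of measure $O(T)$, on which $\cU(t)\ll\m(1+|u|)^{50}$ by \eqref{eq:P1}. The integral is therefore $O(\m/\eta\xi)$, and this is $O(\eta\m T)$ because $T\xi\ge\eta^{-2}$. Hence
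\[
\int_\R\Phi(t)\mathcal M(q,t)\,dt=\big(3+O(\eta)\big)\m T .
\]
As $\mathcal M(q,t)\ge0$, the majorant and the minorant together give \eqref{eq:main}. This proves Theorem \ref{thm:main}.

For Corollary \ref{cor:main}, apply the theorem for each large $Q=2^j$ with
\[
\eta=\max\Big((\log Q)^{-1/8},\ \max_{Q<q\le2Q}\big(T(q)\log Q\big)^{-1/4}\Big).
\]
Then $\eta\to0$, and there are $O(Q(\log Q)^{-3/2+\varepsilon})$ exceptions in $(Q,2Q]$. \qed

\section{Lattices of simultaneous approximations}\label{sec:lattice}

Nothing in this section involves $\pi$. For $N>0$ and $\alpha,\beta\in\R/\Z$ put
\[
\Lambda_N(\alpha,\beta)=\big\{\big(c,\,N(c\alpha-x),\,N(c\beta-y)\big):c,x,y\in\Z\big\}\subset\R^3 .
\]
This lattice has covolume $N^2$. Let $m_1\le m_2\le m_3$ be its successive minima for the maximum norm $|\cdot|$. Minkowski's theorems give $m_1\le N^{2/3}$ and $m_1m_2m_3\asymp N^2$.

\begin{lem}\label{lem:count}
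Let $X\ge N^{2/3}$ and $\Lambda=\Lambda_N(\alpha,\beta)$, and let $\Phi$ be a fixed Schwartz function on $\R^3$. Then
\[
\sum_{v\in\Lambda}\omega\Big(\frac{|v|}X\Big)\ll\frac{X^3}{N^2}+\frac{X^2}{m_1^2},\qquad\sum_{v\in\Lambda}\Phi\Big(\frac vX\Big)=\frac{X^3}{N^2}\int_{\R^3}\Phi+O\Big(\frac{X^2}{m_1^2}\Big).
\]
\end{lem}

\begin{proof}
The number of $v\in\Lambda$ with $|v|\le Y$ is $O(\prod_i(1+Y/m_i))$. Taking $Y=2^jX$ for $j\ge0$, we see that both sums are $O(\prod_i(1+X/m_i))$. Since $X\ge m_1$, the first assertion follows.

If $m_3>X$, the second sum and its main term are both $O(X^2/m_1^2)$. If $m_3\le X$, then $\Lambda$ has a fundamental domain of diameter $O(m_3)$. Comparing the sum with the integral then gives an error $\ll(X^3/N^2)(m_3/X)\ll X^2/m_1m_2$.
\end{proof}

For an integrable function $F\ge0$ on $\R/\Z$ we define
\[
\cI_N(F)=\int_0^1\!\!\int_0^1\frac{F(\alpha)F(\beta)}{m_1(\Lambda_N(\alpha,\beta))^2}\,d\alpha\,d\beta,\qquad\cN_N(F;Y)=\bigg(\sum_{1\le c\le Y}\bigg(\int_{\|c\alpha\|\le Y/N}F(\alpha)\,d\alpha\bigg)^2\bigg)^{1/2}.
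\]
The quantity $\cN_N(F;Y)$ is monotone and subadditive in $F$.

\begin{lem}\label{lem:cusp}
For $0<Z<N$,
\[
\cI_N(F)\le\frac1{Z^2}\Big(\int_0^1F\Big)^2+4\sum_{\substack{Y=2^{-j}Z\ge1\\ j\ge0}}\frac{\cN_N(F;Y)^2}{Y^2}.
\]
\end{lem}

\begin{proof}
The first term accounts for the pairs with $m_1>Z$. Suppose that $m_1\le Y\le Z$. A non-zero lattice vector with $c=0$ has norm at least $N$, so a shortest vector has $c\ne0$. Hence $m_1\ge1$, and there is an integer $1\le c\le Y$ with $\|c\alpha\|\le Y/N$ and $\|c\beta\|\le Y/N$. The integral of $F(\alpha)F(\beta)$ over such pairs is at most $\cN_N(F;Y)^2$. Now sum over the ranges $Y/2<m_1\le Y$.
\end{proof}

The next lemma turns a bound at small moduli into an asymptotic formula at almost all large moduli.

\begin{lem}\label{lem:variance}
Let $N\ge1$, and let $F\ge0$ be a trigonometric polynomial of degree at most $4N$. Suppose that
\begin{equation}\label{eq:K}
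\int_0^1F\le K,\qquad\cN_N(F;Y)\le\frac{KY^{3/2}}N\quad(Y\ge1).
\end{equation}
Then for every $X\ge N^{2/3}$,
\[
\sum_{X<q\le2X}\bigg(\frac1q\sum_{x\bmod q}F\Big(\frac xq\Big)-\int_0^1F\bigg)^2\ll K^2N^{2/3}.
\]
\end{lem}

\begin{proof}
Put $G=F-\int_0^1F$. Convolution with $Nk(N\,\cdot)$ leaves $G$ unchanged, so
\[
\frac1q\sum_{x\bmod q}G\Big(\frac xq\Big)=\frac Nq\int_0^1G(\alpha)\sum_{x\in\Z}k\Big(\frac{N(q\alpha-x)}q\Big)d\alpha .
\]
Let $\Psi\ge\mathbf 1_{[1,2]}$ be smooth and supported on $[\frac12,3]$. Define the Schwartz function
\[
\Phi(u_0,u_1,u_2)=\Psi(u_0)\,u_0^{-2}\,k(u_1/u_0)\,k(u_2/u_0).
\]
We insert the weight $\Psi(q/X)$ and expand the square. The sum to be estimated is then at most
\[
\frac{N^2}{X^2}\int_0^1\!\!\int_0^1G(\alpha)G(\beta)\sum_{v\in\Lambda_N(\alpha,\beta)}\Phi\Big(\frac vX\Big)d\alpha\,d\beta .
\]
The main term of Lemma \ref{lem:count} contributes nothing, because $G$ has mean zero. Since $|G|\le F+K$, the error term contributes $O(N^2\cI_N(F+K))$. We have $\cN_N(1;Y)\le2Y^{3/2}/N$. So \eqref{eq:K} and Lemma \ref{lem:cusp}, with $Z=\frac12N^{2/3}$, give
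\[
N^2\cI_N(F+K)\ll K^2\big(N^2Z^{-2}+Z\big)\ll K^2N^{2/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:hybrid}}

\subsection{Reduction to short sums}

\begin{lem}\label{lem:reduce}
Let $h$ be a gauge. If $\cH(X,N)\le h(X)$ whenever $N\le X^{3/2}$, then $\cH(X,N)\ll h(X)$ for all $X$ and $N$.
\end{lem}

\begin{proof}
The pairs $(\chi,t)$ occurring in \eqref{eq:H} satisfy $1\le r(1+|t|)\le2X$. Split them into the sets $Y/2<r(1+|t|)\le Y$, where $Y=2^{1-j}X$ and $j\ge0$. We claim that each set contributes $O(h(Y)^{1/2})$ to the norm $\cH(X,N)^{1/2}$. By \eqref{eq:gauge} these bounds sum to $O(h(X)^{1/2})$.

If $N\le Y^{3/2}$, the claim follows from the hypothesis. If $N>Y^{3/2}$, we apply Lemma \ref{lem:FE}, in which $\mathfrak c\asymp Y^3$. Given $M$ and $u$, put
\[
y=MN/Y^3,\qquad Y'=Y(1+|u|)(1+y).
\]
Then $r\le Y'$, $|t+u|\le Y'/r$ and $M\le yY^{3/2}\le Y'^{3/2}$. On the set in question, the function $A_M(\chi,t+u)$ therefore has norm at most $\cH(Y',M)^{1/2}\le h(Y')^{1/2}$. By Minkowski's inequality and \eqref{eq:gauge}, the contribution of the set is
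\[
\ll h(Y)^{1/2}\sumd_M\Delta(y)(1+y)^{3/2}\int_\R(1+|u|)^{3/2}\omega(u)\,du\ll h(Y)^{1/2}.\qedhere
\]
\end{proof}

\subsection{The mass near rationals}
For smooth $V$ put
\[
S_{M,V}(\alpha)=\sum_n\frac{\lambda(n)}{\sqrt n}W\Big(\frac nM\Big)V(n)e(n\alpha).
\]
By \eqref{eq:RS} and Parseval's identity, $\int_0^1|S_{M,V}|^2\ll[V]_M^2$.

\begin{lem}\label{lem:arcs}
Let $h$ be a gauge such that $\cH(X,N)\le h(X)$ for all $X$ and $N$. Then for $0<M\le N$ and $Y\ge1$,
\[
\cN_N\big(|S_{M,V}|^2;Y\big)\ll[V]_M^2\,\frac{h(Y)}N .
\]
\end{lem}

\begin{proof}
We may assume that $[V]_M=1$. Put $Y_1=YM/N\le Y$. Then
\[
\int_{\|c\alpha\|\le Y/N}|S_{M,V}(\alpha)|^2\,d\alpha\le\frac1M\int_{|\tau|\le Y_1/c}\ \sum_{x\bmod c}\Big|S_{M,V}\Big(\frac xc+\frac\tau M\Big)\Big|^2d\tau .
\]
We apply Lemma \ref{lem:char} with $\psi=1$ and $w(n)=W(n/M)V(n)e(n\tau/M)$. The function $w_\ell$ has the same shape, with $M/\ell$ in place of $M$ and $V(\ell\,\cdot)$ in place of $V$, and $[V(\ell\,\cdot)]_{M/\ell}=1$. By \eqref{eq:archB}, the right side is
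\begin{equation}\label{eq:arcs}
\ll\frac Y{N(Y_1+c)}\sum_{dr=c}\sum_\ell g(d,\ell)\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}\int_\R|A_{M/\ell}(\chi,t)|^2\,\omega\Big(\frac{ct}{Y_1+c}\Big)dt .
\end{equation}
Split the integers $c\le Y$ into the sets $C/2<Y_1+c\le C$, where $C=2^{1-j}Y$ and $j\ge0$. On such a set we have $r\le C/d$, and the weight in the integral is at most $\omega(rt/(C/d))$. We take the $\ell^2$-norm of \eqref{eq:arcs} over this set, and use Minkowski's inequality in $d$ and $\ell$. By \eqref{eq:weighted}, \eqref{eq:gauge} and \eqref{eq:g}, the norm is
\[
\ll\frac Y{NC}\sum_{d,\ell}g(d,\ell)\,h\Big(\frac Cd\Big)\ll\frac{Y\,h(C)}{NC}\ll\Big(\frac CY\Big)^{1/2}\frac{h(Y)}N .
\]
Summing over $C$ completes the proof.
\end{proof}

\subsection{The recursion}
Fix $X_0\ge1$ and consider the gauge $h(X)=X^{3/2}(1+X/X_0)^{3/2}$. Put
\[
B=\sup\Big\{\frac{\cH(X,N)}{h(X)}:X\ge1,\ N\le X^{3/2}\Big\}.
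\]
The trivial bound $|A_N|^2\ll N$ gives $\cH(X,N)\ll X^3$ in this range, so $B$ is finite. This is the only purpose of $X_0$, and no implied constant below depends on it. Lemmas \ref{lem:reduce} and \ref{lem:arcs}, applied to constant multiples of $Bh$, show that $F=|S_{N,1}|^2$ satisfies
\begin{equation}\label{eq:input}
\cN_N(F;Y)\ll\frac{B\,h(Y)}N\qquad(N>0,\ Y\ge1).
\end{equation}

Now let $X\ge1$ and $\frac12<N\le X^{3/2}$. For $r\le X$, the lower bound in \eqref{eq:char} followed by \eqref{eq:archC} gives
\begin{align*}
\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}\int_{|t|\le X/r}|A_N(\chi,t)|^2\,dt&\ll\sum_{x\bmod r}\int_\R F\Big(\frac xr+\frac\tau N\Big)\omega\Big(\frac{r\tau}X\Big)d\tau\\
&=N\int_0^1F(\alpha)\sum_{x\in\Z}\omega\Big(\frac{N(r\alpha-x)}X\Big)d\alpha .
\end{align*}
We square this and sum over $r\le X$. By Lemma \ref{lem:count},
\[
\cH(X,N)^2\ll N^2\int_0^1\!\!\int_0^1F(\alpha)F(\beta)\sum_{v\in\Lambda_N(\alpha,\beta)}\omega\Big(\frac{|v|}X\Big)d\alpha\,d\beta\ll X^3+X^2N^2\cI_N(F).
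\]
Let $0<\delta\le\frac12$, and apply Lemma \ref{lem:cusp} with $Z=\delta N^{2/3}$. Then $Z<N$ and $Z\le\delta X$. For $Y\le X$ we have $h(Y)^2\le(Y/X)^3h(X)^2$, so \eqref{eq:input} gives
\[
N^2\cI_N(F)\ll\delta^{-2}N^{2/3}+B^2\sum_{Y=2^{-j}Z}\frac{h(Y)^2}{Y^2}\ll\delta^{-2}X+\delta B^2\,\frac{h(X)^2}{X^2}.
\]
Since $X^3\le h(X)^2$, we conclude that $\cH(X,N)^2\le C_0(\delta^{-2}+\delta B^2)h(X)^2$, where $C_0\ge1$ depends only on $\pi$ and $W$. Taking the supremum over $X$ and $N$, we get
\[
B^2\le C_0\big(\delta^{-2}+\delta B^2\big).
\]
The choice $\delta=1/(2C_0)$ gives $B^2\le8C_0^3$. Letting $X_0\to\infty$, we obtain $\cH(X,N)\ll X^{3/2}$ for $N\le X^{3/2}$. Lemma \ref{lem:reduce} extends this to all $N$. \qed

\section{The short sums and the tail}\label{sec:short}

By Theorem \ref{thm:hybrid}, we may now use \eqref{eq:weighted} and Lemma \ref{lem:arcs} with $h(X)\asymp X^{3/2}$. We record two consequences.

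First, for $M\le N$,
\begin{equation}\label{eq:admissible}
|S_{M,V}|^2\ \text{satisfies \eqref{eq:K} with}\ K\ll[V]_M^2 .
\end{equation}

Second, put $A_M^*(\chi)=\int_\R|A_M(\chi,u)|\,\omega(u)\,du$. By \eqref{eq:archA},
\begin{equation}\label{eq:maximal}
\Big|\sum_n\frac{\lambda(n)\chi(n)}{\sqrt n}W\Big(\frac nM\Big)V(n)\Big|\ll[V]_M\,A_M^*(\chi).
\end{equation}
By Cauchy--Schwarz and \eqref{eq:weighted}, uniformly in $M>0$,
\begin{equation}\label{eq:Astar}
\sum_{r\le X}\bigg(\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}A_M^*(\chi)^2\bigg)^2\ll X^3,\qquad\text{and hence}\qquad\sum_{r\le X}\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}A_M^*(\chi)^2\ll X^2 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:tail}}
Decompose $R(\chi,t)$ dyadically. The piece of length $M$ carries the weight $V_t-1$ if $M\le N_0$, and the weight $V_t$ if $M>N_0$. By \eqref{eq:Vt} and \eqref{eq:maximal},
\[
\sup_{|t|\le2}|R(\chi,t)|\ll\sumd_M\delta_MA_M^*(\chi),\qquad\delta_M=\begin{cases}(M/Q^{3/2})^{1/20},&M\le N_0,\\ (1+M/Q^{3/2})^{-1},&M>N_0.\end{cases}
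\]
We have $\sum^d_M\delta_M\ll\cL^3$. The proposition follows from Minkowski's inequality and \eqref{eq:Astar}. \qed

\subsection{Proof of Proposition \ref{prop:short}}
Put $z=(\log Q)^{30}$ and $Q_0=\exp(\cL^3)$, so that $N_0\le Q^{3/2}Q_0^{-12}$. Write $q=q_0q_1$, where the prime factors of $q_0$ are at most $z$ and those of $q_1$ exceed $z$. By Rankin's trick, the number of $q\le2Q$ with $q_0>Q_0$ is at most
\[
2Q\,Q_0^{-1/\log z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll Q\,e^{-\cL^2/30}\cL^3 .
\]
We discard these moduli and call the remaining set $\cQ'$.

Fix $t$ and put $w(n)=n^{-it}\sum^d_{N'<M\le N}W(n/M)$. The Dirichlet polynomial in the proposition is then $A(\chi;w)$. Define $E(q,t)$ by
\begin{equation}\label{eq:E}
\frac1{\phi^*(q_0)\phi(q_1)}\ \sumb_{\chi\bmod q}|A(\chi;w)|^2=\frac12\Sigma(q_0)+E(q,t),\qquad\Sigma(q_0)=\sum_{(n,q_0)=1}\frac{|\lambda(n)w(n)|^2}n .
\end{equation}
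We first show that
\begin{equation}\label{eq:Emean}
\sum_{q\in\cQ'}|E(q,t)|\ll Q(\log Q)^{-12}(1+|t|)^{40}.
\end{equation}

The primitive even characters modulo $q$ are the products $\psi\chi_1$, where $\psi$ and $\chi_1$ are primitive modulo $q_0$ and $q_1$ and have the same parity. Let $S_\psi$ be the exponential sum of Lemma \ref{lem:char}, and put
\[
F_\psi(\alpha)=\tfrac14\big|S_\psi(\alpha)+\psi(-1)S_\psi(-\alpha)\big|^2 .
\]
This is a trigonometric polynomial of degree at most $4N_0$ and mean $\frac12\Sigma(q_0)$. We apply Lemma \ref{lem:char} with $c=q_1$, divide by $q_1$, and average over $\psi$. Every divisor $d>1$ of $q_1$ exceeds $z$, and $\phi^*(q_0)q_1\gg Q\cL^{-2}$. We obtain $|E(q,t)|\ll E_1(q)+E_2(q)$, where
\begin{align*}
E_1(q)&=\frac1{\phi^*(q_0)}\ \sumstar_{\psi\bmod q_0}\bigg|\frac1{q_1}\sum_{x\bmod q_1}F_\psi\Big(\frac x{q_1}\Big)-\int_0^1F_\psi\bigg|,\\
E_2(q)&=\frac{\cL^2}Q\sum_{\substack{dr=q\\ d>z}}\sum_\ell g(d,\ell)\frac r{\phi(r)}\ \sumstar_{\chi\bmod r}|A(\chi;w_\ell)|^2 .
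\end{align*}
In $E_2$ we have merged $\psi$ with the primitive character modulo $q_1/d$.

\emph{The term $E_2$.} By \eqref{eq:maximal},
\[
|A(\chi;w_\ell)|\ll(1+|t|)^{20}\sumd_{M\le N_0}A^*_{M/\ell}(\chi).
\]
So \eqref{eq:Astar} and \eqref{eq:g} give
\[
\sum_{q\in\cQ'}E_2(q)\ll\frac{\cL^2(\log Q)^2}Q(1+|t|)^{40}\sum_{d>z}\sum_\ell g(d,\ell)\frac{Q^2}{d^2}\ll\frac{Q\,\cL^2(\log Q)^2}{\sqrt z}(1+|t|)^{40}.
\]

\emph{The term $E_1$.} We have $\psi(n)=\sum_{b\bmod q_0}c_be(bn/q_0)$ with $\sum|c_b|^2\le1$. Put $V(y)=y^{-it}$. By Cauchy--Schwarz,
\[
F_\psi(\alpha)\ll\log Q\sum_\pm\sum_{b\bmod q_0}\ \sumd_{M\le N_0}\Big|S_{M,V}\Big(\pm\alpha+\frac b{q_0}\Big)\Big|^2 .
\]
If $\|c\alpha\|\le Y/N_0$, then $\|cq_0(\pm\alpha+b/q_0)\|\le q_0Y/N_0$. Hence, for any $F\ge0$,
\[
\cN_{N_0}\big(F(\pm\,\cdot+b/q_0);Y\big)\le\cN_{N_0}(F;q_0Y).
\]
By \eqref{eq:admissible}, the function $F_\psi$ therefore satisfies \eqref{eq:K}, with $N_0$ in place of $N$ and with
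\[
K\ll q_0^{5/2}(\log Q)^2(1+|t|)^{40}.
\]
Since $Q/q_0\ge N_0^{2/3}$, Lemma \ref{lem:variance} applies with $X=Q/q_0$. Using Cauchy--Schwarz in $q_1$ and then summing over $q_0\le Q_0$, we get
\[
\sum_{q\in\cQ'}E_1(q)\ll Q_0^{7/2}Q^{1/2}N_0^{1/3}(\log Q)^2(1+|t|)^{40}\ll Q\,Q_0^{-1/2}(\log Q)^2(1+|t|)^{40}.
\]
This proves \eqref{eq:Emean}.

Next we integrate \eqref{eq:Emean} against $(1+|t|)^{-50}$. It follows that all but $O(Q(\log Q)^{-2})$ moduli $q\in\cQ'$ satisfy
\[
\int_\R|E(q,v)|(1+|v|)^{-50}\,dv\le(\log Q)^{-10}.
\]
The sum $\Sigma(q_0)$ does not depend on $t$. So $E(q,t)$ is a finite linear combination of exponentials $e^{i\theta t}$ with $|\theta|\le2\log Q$. For the moduli just described and for every $t$, it follows that
\[
E(q,t)=\log Q\int_\R E(q,v)\,k\big((v-t)\log Q\big)\,dv\ll(\log Q)^{-9}(1+|t|)^{50}.
\]

Finally, $q_1$ has $O(\log Q)$ prime factors, all larger than $z$. Hence
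\[
2\phi^\flat(q)=\phi^*(q_0)\phi(q_1)\big(1+O(z^{-1}\log Q)\big),
\]
and by Lemma \ref{lem:diag},
\[
\Sigma(q_0)=c_\pi(q_0)\log\frac N{N'}+O\big((\log Q)^\varepsilon\big),\qquad c_\pi(q_0)=c_\pi(q)+O\big(z^{-1/5}\log Q\big).
\]
Substituting these estimates into \eqref{eq:E} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:central}}
It suffices to treat $q\in\cQ$ with $Q$ large. By \eqref{eq:AFE} and \eqref{eq:tail},
\[
\big|L\big(\tfrac12,\pi\otimes\chi\big)\big|\le2\Big|\sumd_{M\le N_0}A_M(\chi,0)\Big|+2|R(\chi,0)| .
\]
The tail contributes $O(Q^3\cL^{12})$ by Proposition \ref{prop:tail}. Put $F=|\sum^d_{M\le N_0}S_{M,1}|^2$. Then $\int_0^1F\ll\log Q$ by \eqref{eq:RS}, and \eqref{eq:char} gives
\[
\sumstar_{\chi\bmod q}\Big|\sumd_{M\le N_0}A_M(\chi,0)\Big|^2\le\sum_{x\bmod q}F\Big(\frac xq\Big).
\]
By \eqref{eq:admissible} and Cauchy--Schwarz, $F$ satisfies \eqref{eq:K} with $N=N_0$ and $K\ll(\log Q)^2$. Lemma \ref{lem:variance} now gives
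\[
\sum_{Q<q\le2Q}\Big(\sum_{x\bmod q}F\Big(\frac xq\Big)\Big)^2\ll Q^3(\log Q)^2+Q^2N_0^{2/3}(\log Q)^4\ll Q^3(\log Q)^2 ,
\]
as required. \qed

\subsection{Proof of Theorem \ref{thm:AP}}
Put $V_1(y)=y^{1/2}V(y/N)$. Since $W(y)+W(2y)=1$ on $[\frac12,1]$, we have
\[
F(\alpha):=\Big|\sum_n\lambda(n)V\Big(\frac nN\Big)e(n\alpha)\Big|^2=\big|S_{N,V_1}(\alpha)+S_{N/2,V_1}(\alpha)\big|^2 .
\]
By \eqref{eq:admissible}, $F$ satisfies \eqref{eq:K} with $K\ll N$. By Parseval's identity, the expression that is squared in Theorem \ref{thm:AP} equals $q^{-1}\sum_{x\bmod q}F(x/q)-\int_0^1F$. The theorem follows from Lemma \ref{lem:variance}. \qed

\appendix

\section{The diagonal term}

Put $B_p(s)=\sum_{\nu\ge0}|\lambda(p^\nu)|^2p^{-\nu s}$. Then $1\le B_p(1)\le1+O(\rho(p)^2/p)\le1+O(p^{-1/5})$.

\begin{lem}\label{lem:diag}
Let $Q$ be large and $1\le q\le2Q$. Then
\[
c_\pi(q)=c_\pi(1)\prod_{p\mid q}B_p(1)^{-1},\qquad(\log Q)^{-\varepsilon}\ll c_\pi(q)\ll1 .
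\]
Moreover, let $\frac12\le N'<N$ be powers of $2$, and put $w(y)=\sum^d_{N'<M\le N}W(y/M)$. Then
\[
\sum_{(n,q)=1}\frac{|\lambda(n)|^2w(n)^2}n=c_\pi(q)\log\frac N{N'}+O\big((\log Q)^\varepsilon\big).
\]
\end{lem}

\begin{proof}
Let $L_p(s)$ be the Euler factor of $L(s,\pi\times\widetilde\pi)$, and put $H_p=B_p/L_p$. Then
\begin{equation}\label{eq:Z}
\sum_{(n,q)=1}\frac{|\lambda(n)|^2}{n^s}=L(s,\pi\times\widetilde\pi)\prod_{p\nmid q}H_p(s)\prod_{p\mid q}L_p(s)^{-1}.
\end{equation}
Let $\sigma=\re s\ge\frac{19}{20}$. For $p\nmid\n$, the coefficient of $p^{-s}$ is $|\lambda(p)|^2$ in both $B_p$ and $L_p$. Hence
\[
H_p(s)=1+O\big(\rho(p)^4p^{-2\sigma}\big)=1+O\big(\rho(p)^2p^{-11/10}\big).
\]
For $p\mid\n$ the functions $H_p$ and $L_p^{-1}$ are holomorphic and bounded. By \eqref{eq:rho}, the first product in \eqref{eq:Z} converges absolutely and is bounded uniformly in $q$. No $H_p(1)$ vanishes, since $L_p$ has no pole at $s=1$. Thus $c_\pi(1)>0$, and the formula for $c_\pi(q)$ follows.

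Put $\delta=1/\cL$. We separate the primes up to $(\log Q)^{30}$, for which $p^\delta\le e^{30}$, from the larger ones. Then \eqref{eq:rho} and the bound $\rho(p)\le p^{2/5}$ give
\[
\sum_{p\mid q}\rho(p)^2p^{-1+\delta}\ll\log\cL .
\]
Hence $\prod_{p\mid q}B_p(1)\ll\cL^{O(1)}$, which gives the lower bound for $c_\pi(q)$. Likewise, the last product in \eqref{eq:Z} is $O(\cL^{O(1)})$ for $\sigma\ge1-\delta$.

For each $M$, the function $y\mapsto W(y)w(My)$ is supported on $[\frac12,2]$ and has bounded derivatives. Mellin inversion and a shift of the contour in \eqref{eq:Z} to $\sigma=1-\delta$ give
\[
\sum_{(n,q)=1}\frac{|\lambda(n)|^2}nW\Big(\frac nM\Big)w(n)=c_\pi(q)\int_0^\infty W\Big(\frac yM\Big)w(y)\frac{dy}y+O\big(\cL^{O(1)}M^{-\delta}\big).
\]
We sum over $N'<M\le N$. Since $\sum^d_MM^{-\delta}\ll\cL$ and $\int_0^\infty w(y)^2\,dy/y=\log(N/N')+O(1)$, the lemma follows.
\end{proof}

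\end{document}
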